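\documentclass[a4paper, 11pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cont}{\mathrm{cont}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator*{\colim}{colim}

\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{cor}[equation]{Corollary}
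\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title{On a $p$-adic version of the Matsushima--Shimura theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, below the middle degree, the torsion cohomology of Hilbert modular and quaternionic Shimura varieties at infinite level carries the trivial action of $\SL_2(F_w)$ for every split place $w$. It follows that completed cohomology is finitely generated over $\Z_p$ in these degrees, and that the cohomology of the arithmetic group with locally analytic coefficients is controlled by Lie algebra cohomology. The proof compares the Hodge--Tate period maps at two different primes.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $K$ be a compact $p$-adic Lie group with Lie algebra $\fg$. Lazard's isomorphism \cite{Lazard}, which Tamme \cite{Tamme} extended to locally analytic representations $V$ on barrelled spaces, reduces the cohomology of $K$ to linear algebra:
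\begin{equation}\label{eq:lazard}
H^*_{\an}(K,V)\cong H^*(\fg,V)^K .
\end{equation}
In the theory of $p$-adic regulators \cite{HK} or of $p$-adic automorphic forms \cite{Emerton}, the group $K$ occurs as the closure of an arithmetic group $\Gamma$, and what one wants to know is $H^*(\Gamma,V)$. The difference between $\Gamma$ and $K$ is measured by the completed cohomology
\[
\tH^i=H^i(\Gamma,C(K,\Z_p))=\lim_s\,\colim_{K'\subset K\text{ open}}H^i(\Gamma\cap K',\Z/p^s).
\]
In general these are large representations of $K$, and even their size is the subject of conjectures \cite{CE}.

For irreducible lattices in $\SL_2(\R)^r$, the corresponding archimedean problem has a classical answer. By the theorem of Matsushima and Shimura \cite{MS} (see \cite[Ch.~III]{Freitag} for the case with cusps), only the constant functions on $\Gamma\backslash\SL_2(\R)^r$ contribute to cohomology in degrees $i<r$. The proof rests on harmonic forms and unitarity, so it gives no information about torsion classes.

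We show that the same phenomenon occurs with torsion coefficients. Let $F$ be a totally real field of degree $d$, let $B$ be a quaternion algebra over $F$ which is split at exactly $r\geq1$ real places, and let $G$ be its group of elements of norm one. We allow $B=M_2(F)$. For a finite abelian group $\Lambda$, the finite adelic points of $G$ act on
\[
\bH^i(\Lambda):=\colim_{\Gamma\subset G(F)}H^i(\Gamma,\Lambda),
\]
where $\Gamma$ runs through the congruence subgroups.

\begin{thm*}
Let $w$ be a finite place of $F$ at which $B$ is split. Then $G(F_w)\cong\SL_2(F_w)$ acts trivially on $\bH^i(\Lambda)$ for every finite abelian group $\Lambda$ and every $i<r$.
\end{thm*}

The place $w$ may divide the order of $\Lambda$, and no Hecke eigensystems are excluded. The range is optimal, because cusp forms contribute in degree $r$. We make no assertion about the places where $B$ ramifies. The Theorem yields the following counterpart of \eqref{eq:lazard} for $\Gamma$.

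\begin{cor*}
Let $p$ be a prime above which $B$ is split. Let $\Gamma=G(F)\cap KK^p$, where $K\subset G(F\otimes\Q_p)$ and $K^p\subset G(F\otimes\A_f^p)$ are compact open subgroups.
\begin{enumerate}
\item[(a)] For $i<r$, the $\Z_p$-module $\tH^i$ is finitely generated, and $K$ acts trivially on it. Its rank is the coefficient of $t^i$ in $(1+t^2)^r/(1-t^2)^d$.
\item[(b)] For every locally analytic representation of $K$ on a Banach space $V$ over a finite extension of $\Q_p$, there is a spectral sequence converging to $H^{*}(\Gamma,V)$ with
\[
E_2^{a,b}=H^a(\fg,V)^K\otimes_{\Z_p}\tH^b\qquad\text{for } b<r .
\]
In particular, $H^i(\Gamma,V)=0$ for $i<r$ as soon as one of the $d$ Casimir operators of $\fg$ is invertible on $V$.
\end{enumerate}
\end{cor*}

Here is the idea of the proof. A split real place $\tau$ determines a Chern class $\omega_\tau$, and by choosing an embedding of $\overline\Q$ we can make $\tau$ lie over any finite place we like. If $\tau$ lies over $w$, the period map shows that every multiple of $\omega_\tau$ is fixed by $G(F_w)$, even on the quotient of the Shimura variety by $G(F_v)$ for an auxiliary place $v$. If $\tau$ lies over $v$, this quotient receives a map from $\bP^1\times X'$, where $X'$ is a Shimura variety of dimension $r-1$ and $\omega_\tau$ has degree one on $\bP^1$. Hence classes on the quotient restrict to $G(F_w)$-invariant classes on $X'$ (Section~\ref{sec:cup}). An induction on $r$, together with a Lefschetz theorem, shows that a counterexample would descend to such a quotient and would be detected on $X'$ (Section~\ref{sec:proof}).

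The group $\bH^1(\Lambda)$ consists of the continuous homomorphisms from the congruence kernel to $\Lambda$. The Theorem is thus an analogue, in all degrees below the rank, of the centrality of the congruence kernel, which Serre proved for Hilbert modular groups \cite{Serre}. A finiteness result like (a) was obtained by Calegari and Emerton for $\SL_n$ in the stable range \cite{CEstable}.

The closest earlier results are the following. Caraiani and Tamiozzo \cite{CT} show that, for odd $p$, the mod $p$ cohomology of Hilbert modular varieties is concentrated in the middle degree after localizing at a maximal ideal whose Galois representation has nonsolvable image. Lan and Pan \cite{LanPan} prove vanishing theorems for rational completed cohomology at sufficiently regular infinitesimal characters. Pan \cite{Pan} studies the rational completed cohomology of Hilbert modular varieties in degrees $i<d$ and shows, among other things, that its dual has codimension at least $3(d-i)$ over the Iwasawa algebra. Part (a) gives the largest possible codimension $3d$, integrally and for every $p$.

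Our main tools are Scholze's period map \cite{Sch15} and Zhang's fibre product formula \cite{Zhang}. The description of the fibres in Section~\ref{sec:fibres} is a form of the geometric Jacquet--Langlands correspondence of \cite{TX, CT}; see also \cite{Jiang, vHS}. It is well known that unipotent elements act on Igusa varieties through a connected group \cite{CS, FS}, and for $p$-adic coefficients our use of this fact is modelled on \cite{Pan22}. The strategy of moving $\tau$ between finite places was suggested by an independence-of-point theorem in geometric Langlands theory \cite{FR}.

\subsection*{Notations and conventions}

We fix $\overline\Q\subset\mathbf C$ and view real places as embeddings $\tau\colon F\to\overline\Q$. Those at which $B$ splits form the set $\Sigma$. We write $G_v=G(F_v)$, $G(\A_f)=G(F\otimes\A_f)$, and so on.

If $B$ is split at the finite place $v$, we let $I_v$ be the augmentation ideal of the abstract group ring $\Z[G_v]$. For a finite set $T$ of such places we put $I_T=\prod_{v\in T}I_v$. Since $G_v$ is perfect, $I_T^2=I_T$. Therefore \emph{the modules killed by $I_T$ are closed under subquotients and extensions}. We apply this to spectral sequences without further comment.

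We fix a prime $p$ and an isomorphism $\mu_p(\overline\Q)\cong\F_p$. Unless indicated otherwise, cohomology has coefficients in $\F_p$. It is \'etale cohomology for schemes and $v$-cohomology for diamonds and stacks. The cohomology of a cofiltered limit of spatial diamonds is the colimit of their cohomology groups. If the residue characteristic is not $p$, higher direct images along qcqs maps commute with base change. See \cite[\S\S14, 17]{Sch17} for both facts.

\section{Unitary Shimura varieties and the period map}
\label{sec:period}

In this section, we realize $\bH^*(\F_p)$ in the cohomology of a moduli space of abelian varieties, and we recall how these can be modified at a prime.

Choose a totally imaginary quadratic extension $E/F$ which splits $B$, and an extension $\tilde\tau$ to $E$ of each real place $\tau$. There is a Hermitian plane $W$ over $E$ with $\mathrm{SU}(W)=G$. It has signature $(1,1)$ at the places in $\Sigma$ and is definite at the other real places. As usual, a totally imaginary element of $E$ adapted to the $\tilde\tau$ turns $W$ into a symplectic space over $\Q$.

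Let $Y$ be the $\overline\Q$-scheme which classifies abelian schemes $A$ up to isogeny with an action of $E$, a compatible polarization up to $\Q^\times$, and an $E$-linear similitude between $W\otimes\A_f$ and the adelic Tate module of $A$. We require that the ranks of the two parts of $\Lie A$ above $\tau$ are given by the signature of $W$ at $\tau$. Then $Y=\lim_U Y_U$, where the $Y_U$ are smooth Shimura varieties of dimension $r$. They are projective if $B$ is a division algebra. Here and below we also allow $r=0$. For $\tau\in\Sigma$, the $\tilde\tau$-part of $\Lie A$ is a $G(\A_f)$-equivariant line bundle $L_\tau$.

\begin{rem}\label{rem:components}
Let $r\geq1$. By complex uniformization and strong approximation, $G(\A_f)$ preserves each connected component of $Y$. The cohomology of a component is $\bH^*(\F_p)$, with the action twisted by conjugation with an adelic similitude. These groups are the stalks of a sheaf on the profinite set $\pi_0(Y)$ whose global sections are $H^*(Y)$. Hence $I_w$ kills $H^i(Y)$ if and only if it kills $\bH^i(\F_p)$. In particular, this property does not depend on $E$ and $W$.
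\end{rem}

Let $\ell$ be any prime, let $C$ be a completed algebraic closure of $\Q_\ell$, and choose $\iota\colon\overline\Q\to C$. We say that $\tau$ \emph{lies over} the place of $F$ induced by $\iota\tau$. For any $\tau$ and any $v\mid\ell$ there is an $\iota$ such that $\tau$ lies over $v$.

Let $X$ be the locus of good reduction in the diamond associated with $Y_C$. It is spatial, and
\[
H^*(Y)\cong H^*(X)
\]
if $B$ is a division algebra or if $\ell\neq p$. In the first case $X$ is the whole diamond; for the second see \cite[Cor.~5.20]{LanStroh}.

Let $\bP_\tau$ be the projective line of $W\otimes_{E,\iota\tilde\tau}C$, and let $\Fl=\prod_{\tau\in\Sigma}\bP_\tau$. We identify $\Fl$ with the variety of $E$-stable Lagrangians in $W\otimes_\Q C$ of the given signature. The Hodge--Tate filtration $\Lie A\subset W\otimes\cO$, in which we trivialize the Tate twist, defines the equivariant period map
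\[
\pi=(\pi_\tau)\colon X\to\Fl,\qquad \pi_\tau^*\cO(-1)\cong L_\tau .
\]
If $\tau$ lies over $v$, then $G(\A_f)$ acts on $\bP_\tau$ and on $\cO(-1)$ through $G_v$.

For a perfectoid space $S$ over $C$, let $\Delta$ be the divisor defined by $S$ on its Fargues--Fontaine curve. For $y\in\Fl(S)$, let
\[
W\otimes\cO\subset\cE_y\subset W\otimes\cO(\Delta)
\]
be the vector bundle such that $\cE_y/(W\otimes\cO)$ is the Lagrangian $y$. It has an action of $E$ and a symplectic form with values in $\cO(\Delta)$. An \emph{isometry} is an isomorphism preserving both.

\begin{prop}\label{prop:modify}
Let $W'$ be a second Hermitian plane, with associated objects $X'$ and $\Fl'$, and fix an isometry $W\otimes\A_f^\ell\cong W'\otimes\A_f^\ell$. For $y\in\Fl(S)$ and $y'\in\Fl'(S)$, every isometry $\beta\colon\cE_y\to\cE_{y'}$ induces a $G(\A_f^\ell)$-equivariant isomorphism
\[
X\times_{\Fl}S\cong X'\times_{\Fl'}S
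\]
over $S$. This is compatible with base change and composition. If $W=W'$ and $\beta$ is given by $g\in G(F\otimes\Q_\ell)$, it is the action of $g$.
\end{prop}
\begin{proof}
Forget the action of $E$. Let $\widetilde X$ be the locus of good reduction in the Siegel variety of infinite level attached to $W$, and let $\widetilde\Fl$ be the Lagrangian Grassmannian. By \cite[Thm.~1.3]{Zhang} (see also \cite{DHKZ}), in the limit over the level away from $\ell$, there is a $v$-stack $\mathrm{Igs}$ such that
\[
\widetilde X\cong\mathrm{Igs}\times_{\mathrm{Bun}_{\GSp}}\widetilde\Fl .
\]
Here the second projection is the period map, $\widetilde\Fl\to\mathrm{Bun}_{\GSp}$ is $y\mapsto\cE_y$, the group $\GSp(\A_f^\ell)$ acts on the first factor, and $\GSp(\Q_\ell)$ acts on the second. Since $W\otimes\Q_\ell$ and $W'\otimes\Q_\ell$ are isomorphic as symplectic spaces, the same stack $\mathrm{Igs}$ serves for $W'$. So $\beta$ induces an isomorphism between the fibre of $\widetilde X$ over $y$ and the fibre of $\widetilde X'$ over $y'$, with the stated compatibilities.

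The group $E^1$ of elements of relative norm one acts on both fibres by changing the level structure. As $\beta$ is $E$-linear, the isomorphism commutes with this action. A point is fixed by $e\in E^1$ exactly if the action of $e$ on its Tate module comes from a quasi-isogeny, which is then unique. Since $E^1$ spans $E$ over $\Q$, the fixed points are the abelian schemes with a compatible action of $E$. Their signature is read off from $y$, respectively $y'$. So the fixed loci are $X\times_\Fl S$ and $X'\times_{\Fl'}S$.
\end{proof}

Let $w\mid\ell$ be split in $B$, and let $\tau\in\Sigma$ lie over $w$. Identify $G_{F_w}$ with $\SL_2$, write $n(b)$ for the upper unipotent matrix with entry $b$, and let $\infty\in\bP_\tau$ be the fixed point of these matrices.

\begin{lemma}\label{lem:unipotent}
The action of $F_w$ on $Z=\pi_\tau^{-1}(\infty)$ through $n$ extends to an action of a group $\D\supset F_w$ which commutes with $G(\A_f^\ell)$. As a pointed diamond, $\D$ is a perfectoid open unit disc.
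\end{lemma}
\begin{proof}
The embedding $\iota\tau$ singles out a component $\Delta_\tau$ of the pull-back of $\Delta$ to the Fargues--Fontaine curve for $F_w$. Let $\D(S)=H^0(\cO(\Delta_\tau))$. This is the Banach--Colmez space of a line bundle of degree one, hence a perfectoid open disc \cite[Prop.~II.2.2]{FS}. It contains $H^0(\cO)=F_w$.

For $b\in\D(S)$, the matrix $n(b)$ is an isometry of $W\otimes\cO$ away from $\Delta_\tau$. Let $y\in\Fl(S)$ with $y_\tau=\infty$, and let $t$ be a local equation of $\Delta_\tau$. The $\tilde\tau$-part of the completion of $\cE_y$ along $\Delta$ has the basis $t^{-1}e_1,e_2$. It is preserved by $n(b)$, because $b$ has at most a simple pole. By duality, so is the conjugate part. Thus $n(b)$ is an isometry $\cE_y\to\cE_{y'}$, where $y'_\tau=\infty$ and the other coordinates of $y'$ are translates of those of $y$. Now apply Proposition~\ref{prop:modify}.
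\end{proof}

\section{Fibres of the period map}
\label{sec:fibres}

The aim of this section is to relate $X$ to Shimura varieties of smaller dimension. Throughout it, we assume that $\ell\neq p$, that $\ell$ splits completely in $F$, and that all places of $F$ above $\ell$ are inert in $E$. We call such a prime \emph{auxiliary}.

Let $\tau\in\Sigma$ lie over $v=v_\tau$. Let $P_\tau\subset\bP_\tau$ be the set of points given by isotropic lines in $W_v$, and let $\Omega_\tau$ be its complement. If $B$ is split at $v$, then $P_\tau\cong\bP^1(\Q_\ell)$ and $\Omega_\tau$ is Drinfeld's half plane. Otherwise $\Omega_\tau=\bP_\tau$. In both cases $\Omega_\tau$ is connected.

By the classification of Hermitian forms, there is a plane $W'$ which has signature $(2,0)$ at $\tau$, is not isometric to $W$ at $v$, and is isometric to $W$ at all other places. Its quaternion algebra $B'$ differs from $B$ exactly at $\tau$ and $v$. The associated space $X'$ has dimension $r-1$.

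\begin{prop}\label{prop:fibre}
There is a diamond $M_\tau$ with commuting actions of $G_v$ and $G'_v$, and a $G_v$-equivariant $G'_v$-torsor $M_\tau\to\Omega_\tau$, with the following properties.
\begin{enumerate}
\item[(i)] There is an isomorphism $X\times_{\bP_\tau}M_\tau\cong X'\times M_\tau$ over $M_\tau$. It is equivariant for $G_v$ (acting trivially on $X'$), for $G'_v$ (acting trivially on $X$), and for $G_u=G'_u$ when $u\neq v$.
\item[(ii)] If $B$ is split at $v$, then $[M_\tau/G_v]\cong\bP^1$, and the pull-back of $\cO(-1)$ from $\bP_\tau$ descends to $\cO(1)$.
\end{enumerate}
\end{prop}
\begin{proof}
The $v$-part of $\cE_y$ depends only on $z=y_\tau$; call it $\cE_z$. The other parts do not depend on $z$ and are the same for $W$ and $W'$. We view $\cE_z$ as a Hermitian bundle of rank two on the curve for $E_v$, where $\Delta$ splits into $\Delta_1$, belonging to $\iota\tilde\tau$, and its conjugate $\Delta_2$. It arises from $W_v\otimes\cO$ by allowing a pole at $\Delta_1$ in the direction $z$ and a pole at $\Delta_2$ in the direction $z^\perp$. So it has degree two. The corresponding bundle for $W'$ is $W'_v\otimes\cO(\Delta_1)$.

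Let $z$ be a geometric point. A line subbundle of $\cE_z$ of degree at least two meets $W_v\otimes\cO$ in a subsheaf of nonnegative degree. It therefore comes from a line in $W_v$ whose two components are $z$ and $z^\perp$, and this line is isotropic. So $\cE_z$ is semistable for $z\in\Omega_\tau$, and $\cE_z(-\Delta_1)$ is the constant bundle attached to some Hermitian plane. Its determinant is $\det W_v\otimes\cO(\Delta_2-\Delta_1)$. The $\mathrm U(1)$-bundle $\cO(\Delta_2-\Delta_1)$ has nontrivial Kottwitz invariant in $\Z/2$, so the plane is $W'_v$.

The bundle $\det\cE_z$ is independent of $z$. Fix an isometry of it with the determinant of $W'_v\otimes\cO(\Delta_1)$. Let $M_\tau$ classify the pairs $(z,\beta)$, where $\beta\colon\cE_z\to W'_v\otimes\cO(\Delta_1)$ is an isometry with this determinant. A bundle which is trivial at all geometric points is trivial pro-\'etale locally \cite[Thm.~III.2.4]{FS}, so $M_\tau$ is a $G'_v$-torsor over $\Omega_\tau$. Proposition~\ref{prop:modify} gives (i).

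For (ii), send $(z,\beta)$ to $\cF=\beta(W_v\otimes\cO)$. This is a self-dual subsheaf of $W'_v\otimes\cO(\Delta_1)$ of colength one at $\Delta_1$ and at $\Delta_2$. Such subsheaves are parametrized by the projective line of quotients of the fibre at $\Delta_1$. All of them are semistable: a line subbundle of positive degree would come from an isotropic line in $W'_v$, and $W'_v$ is anisotropic. Comparing determinants, we see that each of them is pro-\'etale locally isometric to $W_v\otimes\cO$. Hence $M_\tau\to\bP^1$ is a $G_v$-torsor. The tautological quotient $\cO(1)$ pulls back to the part of $\cE_z/(W_v\otimes\cO)$ at $\Delta_1$, which is the line $z$.
\end{proof}

For $\emptyset\neq J\subset\Sigma$, put $\Omega_J=\prod_{\tau\in J}\Omega_\tau$ and $M_J=\prod_{\tau\in J}M_\tau$, and let $X_J\subset X$ be the preimage of $\Omega_J$. The places $v_\tau$ are distinct, so we can apply the Proposition for each $\tau\in J$. This gives
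\[
X_J\times_{\Omega_J}M_J\cong X^{(J)}\times M_J ,
\]
where $X^{(J)}$ has dimension $r-|J|$ and belongs to an algebra which agrees with $B$ at the finite places not dividing $\ell$.

\begin{rem}\label{rem:local-system}
Let $\cH_J^b$ be the $b$-th direct image of $\F_p$ along $X_J\to\Omega_J$. By base change, it becomes constant on $M_J$, with value $H^b(X^{(J)})$. Its global sections are the locally constant functions $M_J\to H^b(X^{(J)})$ which are equivariant for $G'_J=\prod_{\tau\in J}G'_{v_\tau}$. Since $\Omega_J$ is connected, the values of such a function form a single orbit. This has three consequences.
\begin{enumerate}
\item[(a)] A global section which vanishes at one point is zero.
\item[(b)] The constant functions embed $H^b(X^{(J)})^{G'_J}$ in $H^0(\Omega_J,\cH^b_J)$.
\item[(c)] If $B$ is split above $\ell$, then $G_{v_\tau}$ acts trivially on $H^0(\Omega_J,\cH_J^b)$ for $\tau\in J$.
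\end{enumerate}
Indeed, in (c) the group $G'_J$ is compact, so the orbit is finite. The function then factors through the finite set $\pi_0(M_J/U)$ for some open subgroup $U\subset G'_J$, and $G_{v_\tau}$ has no proper subgroup of finite index.
\end{rem}

\begin{lemma}\label{lem:lefschetz}
Assume that $B$ is split above $\ell$. For $i<r$, the restriction map $H^i(X)\to H^i(\bigcup_{\tau\in\Sigma}X_{\{\tau\}})$ is injective.
\end{lemma}
\begin{proof}
The union is the preimage of $\Fl\setminus P$, where $P=\prod_\tau P_\tau$ is a profinite set of $C$-points. Let $j\colon Y_U\to Y_U^*$ be the minimal compactification, viewed as a rigid space over $C$. By \cite[Thm.~4.1.1]{Sch15}, $\pi$ extends to the limit of the $Y_U^*$, and $\Fl$ has a cover by affinoids whose preimages come from affinoids in $Y_U^*$ for all small $U$. Rational subsets inherit this property. Covering $P$ by finitely many small disjoint polydiscs, we obtain an open neighbourhood $D$ of $P$ whose preimage comes from an affinoid $Q_U\subset Y_U^*$.

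Choose a quasi-compact open $D'\subset\Fl\setminus P$ with $D\cup D'=\Fl$. For small $U$, its preimage in $X$ comes from a quasi-compact open $Q'_U\subset Y_U$. We claim that $Q_U\cup Q'_U=Y_U^*$. By quasi-compactness, this can be checked on $C$-points. If an abelian variety in $Y(C)$ has bad reduction, the Tate module of its toric part is an isotropic $E\otimes\Q_\ell$-line contained in the Hodge--Tate filtration. So its period lies in $P$. By continuity the same holds for the cusps, and the claim follows.

Let $x$ be in the kernel. For small $U$, it comes from a class in $H^i(Y_U)=H^i(Y_U^*,Rj_*\F_p)$ which vanishes on $Q'_U$. On the other hand, a Zariski-constructible $\F_p$-sheaf on an affinoid of dimension $r$ over $C$ has no cohomology above degree $r$, since $p\neq\ell$ (\cite{Hansen}, \cite[Thm.~7.3]{BM}). So every class $x^\vee\in H_c^{2r-i}(Y_U)=H^{2r-i}(Y_U^*,j_!\F_p)$ vanishes on $Q_U$. It follows that $x\cup x^\vee=0$, and Poincar\'e duality gives $x=0$.
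\end{proof}

\section{Cup product with a Chern class}
\label{sec:cup}

We now compare the period maps at two primes. In this section, $B$ is a division algebra, $\tau\in\Sigma$, and $v,w$ are split finite places of different residue characteristics.

Let $U_0,U_1\subset G_v$ be the stabilizers of two adjacent vertices of the Bruhat--Tits tree, and let $U_{01}=U_0\cap U_1$. We define $H^*_{G_v}(Y)$ to be the cohomology of the diagram of schemes
\[
Y/U_0\longleftarrow Y/U_{01}\longrightarrow Y/U_1 .
\]
It is a graded ring with an action of $G_w$, and $L_\tau$ has a $G_w$-invariant Chern class $\omega_\tau\in H^2_{G_v}(Y)$.

Choose any $\ell$ and $\iota$. Since the tree is contractible, every abelian sheaf $\cF$ on the stack $[X/G_v]$ gives an exact triangle
\begin{equation}\label{eq:tree}
R\Gamma([X/G_v],\cF)\to\bigoplus_{k=0,1}R\Gamma(X/U_k,\cF)\to R\Gamma(X/U_{01},\cF).
\end{equation}
The same holds after any base change of $[X/G_v]$. The three quotients by compact groups are limits of smooth projective varieties $Y_U$ along finite \'etale maps. In particular,
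\begin{equation}\label{eq:independent}
H^*_{G_v}(Y)\cong H^*([X/G_v]),
\end{equation}
compatibly with products, Chern classes, and the action of $G_w$. The left-hand side does not depend on $\ell$ and $\iota$.

\begin{prop}\label{prop:cup}
The group $G_w$ acts trivially on $\omega_\tau\cup H^*_{G_v}(Y)$.
\end{prop}
\begin{proof}
Let $\ell$ be the residue characteristic of $w$, and choose $\iota$ such that $\tau$ lies over $w$. Then $\pi_\tau$ descends to a map $[X/G_v]\to\bP_\tau$, and $\omega_\tau$ is the pull-back of $c_1(\cO(-1))$. So $\omega_\tau$ vanishes over $\bP_\tau\setminus\{\infty\}$.

The space $\omega_\tau\cup H^*_{G_v}(Y)$ is stable under $G_w$, and $G_w$ is generated by the conjugates of the matrices $n(b)$. It is therefore enough to prove that $\omega_\tau\cup y=0$ for $y=n(b)^*\xi-\xi$, where $b\in F_w$ and $\xi\in H^i([X/G_v])$.

Let $\cZ=[Z/G_v]$ be the fibre over $\infty$. By Lemma~\ref{lem:unipotent}, the disc $\D$ acts on $\cZ$. Choose a closed perfectoid disc $D\subset\D$ around $0$, with coordinate $T$ of norm one, such that $|T(b)|<1$. Let $\eta\in H^i(D\times\cZ)$ be the pull-back of $\xi$ under the action. Then $y|_\cZ=b^*\eta-0^*\eta$.

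If $\ell\neq p$, Lemma~\ref{lem:homotopy} in the Appendix gives $y|_\cZ=0$. Now $Z$ is the limit of the preimages of the closed discs around $\infty$. Using \eqref{eq:tree}, we see that $y$ vanishes over one of these discs. This disc and $\bP_\tau\setminus\{\infty\}$ form an open cover of $\bP_\tau$, so $\omega_\tau\cup y=0$.

If $\ell=p$, the same Lemma shows that the image of $y$ in $H^i(\cZ,\cO^+/p)$ is killed by $p^c$ for some rational $c<1$. The cohomology of $\cO^+/p$ almost commutes with the above limit. After increasing $c$ slightly, the same argument thus shows that $p^c$ kills the image of $\omega_\tau\cup y$ under
\[
H^{i+2}([X/G_v])\otimes\cO_C/p\to H^{i+2}([X/G_v],\cO^+/p).
\]
The corresponding map for a smooth proper variety is an almost isomorphism \cite[Thm.~5.1]{Sch13}. By passage to the limit and \eqref{eq:tree}, so is this one. Since $c<1$, it follows that $\omega_\tau\cup y=0$.
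\end{proof}

\begin{cor}\label{cor:restriction}
Assume that $v$ divides an auxiliary prime $\ell$, and choose $\iota$ such that $\tau$ lies over $v$. Identify $X'$ with a fibre of $\pi_\tau$ by means of a $C$-point of $M_\tau$. Then $G_w$ acts trivially on the image of
\[
H^i([X/G_v])\to H^i(X)\to H^i(X').
\]
\end{cor}
\begin{proof}
Proposition~\ref{prop:fibre} gives a $G_w$-equivariant map
\[
f\colon X'\times\bP^1=X'\times[M_\tau/G_v]\to[X/G_v]
\]
such that $f^*\omega_\tau$ is the generator $h$ of $H^2(\bP^1)$. If $\xi$ has image $x'\in H^i(X')$, the K\"unneth formula gives $f^*\xi=x'\otimes1+x''\otimes h$ for some $x''$. Hence $f^*(\omega_\tau\cup\xi)=x'\otimes h$. By \eqref{eq:independent} and Proposition~\ref{prop:cup}, this class is fixed by $G_w$.
\end{proof}

\section{Cohomology below the middle degree}
\label{sec:proof}

In this section, we prove the Theorem by induction on $r$. Fix a split place $w$. In the next two lemmas we assume the following.
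\begin{equation}\label{eq:hyp}
\begin{minipage}{0.85\textwidth}
For every quaternion algebra over $F$ which is split at $w$ and at exactly $r'<r$ real places, $I_w$ kills the cohomology of the associated schemes $Y$ in degrees less than $r'$.
\end{minipage}
\end{equation}
Let $\ell$ be an auxiliary prime such that $w\nmid\ell$ and $B$ is split above $\ell$. Choose $\iota$, and put $S=\{v_\tau\mid\tau\in\Sigma\}$.

\begin{lemma}\label{lem:first}
We have $I_wH^i(X)=0$ for $i<r-1$, and $I_wI_SH^{r-1}(X)=0$.
\end{lemma}
\begin{proof}
Let $\emptyset\neq J\subset\Sigma$. By \eqref{eq:hyp}, $I_w$ kills the sheaves $\cH_J^b$ for $b<r-|J|$. By the Leray spectral sequence, it kills $H^b(X_J)$ for these $b$, and it kills the kernel of $H^b(X_J)\to H^0(\Omega_J,\cH_J^b)$ for $b=r-|J|$. So $H^{r-|J|}(X_J)$ is killed by $I_wI_S$, by Remark~\ref{rem:local-system}(c). Now use Lemma~\ref{lem:lefschetz} and the Mayer--Vietoris spectral sequence
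\[
E_1^{a,b}=\bigoplus_{|J|=a+1}H^b(X_J)\Rightarrow H^{a+b}\Bigl(\bigcup\nolimits_\tau X_{\{\tau\}}\Bigr).\qedhere
\]
\end{proof}

Let $v=v_\tau\in S$, and let $\rho\colon H^{r-1}(X)\to H^{r-1}(X')$ be the restriction to a fibre of $\pi_\tau$, as in Corollary~\ref{cor:restriction}.

\begin{lemma}\label{lem:second}
Let $T$ be a finite set of split places with $w\in T$ and $v\notin T$. If $I_vI_TH^{r-1}(X)=0$, then $I_T$ kills the kernel of $\rho$.
\end{lemma}
\begin{proof}
Let $\cH^b=R^b\pi_{\tau*}\F_p$, a sheaf on all of $\bP_\tau$. The groups $G_u$ with $u\in T$ act on it. For $b<r-1$, its restriction to $\Omega_\tau$ is killed by $I_w$. So every element of $I_w$ maps $\cH^b$ into its subsheaf of sections supported on $P_\tau$. This subsheaf has no higher cohomology, because $P_\tau$ is a profinite set of $C$-points. Hence $I_w$ kills $H^a(\bP_\tau,\cH^b)$ for $a>0$ and $b<r-1$. It therefore kills the kernel and the cokernel of the edge map
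\[
e\colon H^{r-1}(X)\to H^0(\bP_\tau,\cH^{r-1}).
\]
In particular, $I_vI_T$ kills the target of $e$.

Suppose that $\rho(x)=0$. By Remark~\ref{rem:local-system}(a), the section $e(x)$ is supported on $P_\tau$. Write $P_\tau$ as a disjoint union of two nonempty compact open sets, and write $e(x)=s_1+s_2$ accordingly. For $\alpha\in I_T$, the section $\alpha s_k$ is $G_v$-invariant, and its support is a proper subset of $P_\tau$. Since $G_v$ acts transitively on $P_\tau$, this section is zero. Thus $I_Tx\subset\ker e$, and $I_Tx=I_wI_Tx=0$.
\end{proof}

\begin{proof}[Proof of the Theorem]
By d\'evissage we may assume that $\Lambda=\F_p$. By Remark~\ref{rem:components}, we have to show that $I_wH^i(Y)=0$ for $i<r$. For $r=0$ there is nothing to prove, so we may assume \eqref{eq:hyp}. For given $r$ we treat division algebras before $M_2(F)$.

Choose two primes $\ell_1\neq\ell_2$ which split completely in $F$, are different from $p$ and from the residue characteristic of $w$, and above which $B$ is split. Then choose $E$ such that both primes are auxiliary. Fix embeddings $\iota_1,\iota_2$, and let $S_1,S_2$ be the corresponding sets of places. Lemma~\ref{lem:first} settles the degrees $i<r-1$.

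Suppose that $I_wH^{r-1}(Y)\neq0$. Let $T$ be maximal among the sets with $w\in T\subset\{w\}\cup S_1\cup S_2$ and
\[
N:=I_TH^{r-1}(Y)\neq0 .
\]
Note that $N=I_TN=I_wN$. By Lemma~\ref{lem:first}, there are places $v_1\in S_1\setminus T$ and $v_2\in S_2\setminus T$. By maximality, $G_{v_1}$ and $G_{v_2}$ act trivially on $N$.

We work with $\iota_1$. Let $\tau\in\Sigma$ lie over $v_1$, and consider the restriction $\rho$ to the fibre $X'$. If $\rho(N)$ were zero, Lemma~\ref{lem:second} would give $N=I_TN=0$. Hence
\begin{equation}\label{eq:nonzero}
I_w\rho(N)=\rho(N)\neq0 .
\end{equation}

Assume first that $B$ is a division algebra. In the Hochschild--Serre spectral sequence
\[
H^a_{\cont}(G_{v_1},H^b(X))\Rightarrow H^{a+b}([X/G_{v_1}]),
\]
the rows $b<r-1$ are killed by $I_w$. So $I_w$ kills the cokernel of
\[
H^{r-1}([X/G_{v_1}])\to H^{r-1}(X)^{G_{v_1}},
\]
and $N=I_wN$ lies in the image. Corollary~\ref{cor:restriction} now gives $I_w\rho(N)=0$, contradicting \eqref{eq:nonzero}.

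Finally, let $B=M_2(F)$. Let $W^+$ be the Hermitian plane which has signature $(1,1)$ at $\tau$ and differs from $W'$ exactly at $\tau$ and $v_2$. Its quaternion algebra is split at $r$ real places and ramified at $v_1$ and $v_2$. By the case just proved, $I_wH^{r-1}(Y^+)=0$.

Pass to the prime $\ell_2$ and to an embedding for which $\tau$ lies over $v_2$, and apply Section~\ref{sec:fibres} to $W^+$. Now $\Omega_\tau=\bP_\tau$, and the fibres of $X^+\to\bP_\tau$ belong to $W'$, so their cohomology is $H^*(Y')$. By \eqref{eq:hyp} and the Leray spectral sequence, $I_w$ kills the cokernel of
\[
H^{r-1}(X^+)\to H^0(\bP_\tau,\cH^{r-1}_{\{\tau\}}).
\]
It therefore kills the target. By Remark~\ref{rem:local-system}(b), the target contains $H^{r-1}(Y')^{G_{v_2}}$, and this group contains $\rho(N)$ because $\rho$ is $G_{v_2}$-equivariant. Again this contradicts \eqref{eq:nonzero}.
\end{proof}

\section{Completed cohomology and Lie algebra cohomology}
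\label{sec:lie}

It remains to deduce the Corollary. We keep its notation. Since $\Gamma$ is of type $\mathrm{FP}_\infty$, its cohomology with coefficients in a module is computed by a complex whose terms are finite powers of that module. In particular, the groups $H^i(\Gamma,C(K,\Z/p^s))$ are admissible smooth representations of $K$, and $\tH^*[1/p]$ is the cohomology of a complex $C^\bullet$ of admissible Banach representations. The differentials of $C^\bullet$ are strict (see \cite{Emerton, CE}).

\begin{proof}[Proof of the Corollary]
The spectral sequence
\[
H^a_{\cont}(K^p,\bH^b(\Z/p^s))\Rightarrow H^{a+b}(\Gamma,C(K,\Z/p^s))
\]
is equivariant for $G(F\otimes\Q_p)$. By the Theorem, $I_w$ kills the abutment in degrees less than $r$, for every $w\mid p$. An admissible smooth $\Z/p^s$-representation with trivial action is finite. So for $i<r$, the module $\tH^i$ is profinite with trivial action, and $\tH^i/p\subset H^i(\Gamma,C(K,\F_p))$ is finite. Hence $\tH^i$ is finitely generated.

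Next we prove (b). The terms of $C^\bullet\widehat\otimes V$ are powers of $C(K,V)$. They are acyclic for continuous cohomology, and their invariants form the complex computing $H^*(\Gamma,V)$. Since $\widehat\otimes V$ preserves strictly exact sequences, we obtain a spectral sequence
\[
H^a_{\cont}(K,\tH^b[1/p]\,\widehat\otimes\,V)\Rightarrow H^{a+b}(\Gamma,V).
\]
For $b<r$, the left-hand side is $H^a_{\cont}(K,V)\otimes\tH^b$. Continuous and locally analytic cohomology of $V$ agree \cite{RJRC}, so \eqref{eq:lazard} gives the stated form. A Casimir operator acts as zero on $H^*(\fg,V)$, which proves the last assertion of (b).

Finally we compute the ranks. Let $R$ be the algebra of continuous inhomogeneous cochains of $K$ with values in $\Q_p$. By Lazard's theorem, $H^*(R)=H^*(\fg,\Q_p)$ is an exterior algebra on $d$ generators of degree three. For a bounded below complex $Q$ of admissible Banach representations, let $R(Q)$ be the $R$-module of continuous cochains with values in $Q$. Restriction to the trivial subgroup gives a natural map
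\[
\Phi(Q):=\Q_p\otimes^L_RR(Q)\to Q ,
\]
and there is the Eilenberg--Moore spectral sequence
\begin{equation}\label{eq:EM}
\Tor^{H^*(R)}(\Q_p,H^*(R(Q)))\Rightarrow H^*(\Phi(Q)).
\end{equation}
Its initial term is the cohomology of a Koszul complex. As a vector space with its total grading, this complex is $H^*(R(Q))\otimes\Q_p[u_1,\dots,u_d]$ with $\deg u_k=2$. Hence $\Phi(\tau_{\geq r}C^\bullet)$ has no cohomology below degree $r$. Moreover, $\Phi(Q)\to Q$ is a quasi-isomorphism for $Q=\Q_p$, and thus for $Q=\tau_{<r}C^\bullet$. We conclude that $H^i(\Phi(C^\bullet))\cong\tH^i[1/p]$ for $i<r$.

Now $H^*(R(C^\bullet))=H^*(\Gamma,\Q_p)$. In degrees less than $r$, this is spanned by products of Chern classes and has Poincar\'e series $(1+t^2)^r$ (\cite{MS}, \cite[Ch.~III]{Freitag}). So the Koszul complex is concentrated in even degrees in this range. The formula in (a) follows once we know that no differential, in the Koszul complex or in \eqref{eq:EM}, leads from total degree $r-1$ to total degree $r$.

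Such a differential can only be nonzero if $r\geq3$ is odd, and the first nonzero one has target $H^r(\Gamma,\Q_p)$. Pass to the colimit over the level at a split place $v\nmid p$. This is injective on $H^r(\Gamma,\Q_p)$ and changes nothing in lower degrees. The differential becomes $G_v$-equivariant, with trivial action on its source. By the cited description of cohomology, the target consists of classes of cusp forms and holomorphic Eisenstein series. It has no nonzero $G_v$-invariants, since a $G_v$-invariant automorphic form is constant by strong approximation. So the differential is zero.
\end{proof}

\appendix
\section*{Appendix: A homotopy lemma}

Let $C$ have residue characteristic $\ell$, and let $D=\Spa C\langle T^{1/\ell^\infty}\rangle$ be the closed perfectoid disc. Let $\cZ$ be a spatial diamond over $C$, or the stack $[Z/G_v]$ from the proof of Proposition~\ref{prop:cup}. We fix a compatible system of rational powers of $p$ in $C$.

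\begin{lemma}\label{lem:homotopy}
Let $b\in D(C)$ with $|T(b)|<1$, let $\eta\in H^i(D\times\cZ)$, and put $y=b^*\eta-0^*\eta\in H^i(\cZ)$. If $\ell\neq p$, then $y=0$. If $\ell=p$, the image of $y$ in $H^i(\cZ,\cO^+/p)$ is killed by $p^c$ for some rational number $c<1$.
\end{lemma}
\begin{proof}
If $\ell\neq p$, the disc is $\F_p$-acyclic. So $H^*(\cZ)\cong H^*(D\times\cZ)$, by base change and, for the stack, by \eqref{eq:tree}. This gives $y=0$.

Let $\ell=p$ and $N=H^i(\cZ,\cO^+/p)$. The map
\[
\kappa\colon\bigoplus_{a\in\Z[1/p],\,a\geq0}N\cdot T^a\to H^i(D\times\cZ,\cO^+/p)
\]
is an almost isomorphism. For an affinoid perfectoid space this follows from the almost acyclicity of $\cO^+/p$. It extends to spatial diamonds by choosing a hypercover by affinoid perfectoid spaces, and to the stack by \eqref{eq:tree}.

From now on we identify $\eta$ and $y$ with their images in the cohomology of $\cO^+/p$. Write $p^{1/2}\eta=\kappa(\sum_a x_aT^a)$, and let $\mathcal A$ be the finite set of $a>0$ with $x_a\neq0$. Since $|T(b)|<1$, there is a rational number $0<\epsilon\leq1/2$ such that $p^\epsilon$ divides $T^a(b)$ for all $a\in\mathcal A$. Choose $0<\delta<\epsilon$ and write $p^\delta\eta=\kappa(\sum_a x'_aT^a)$.

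The element $\sum_a(p^{1/2-\delta}x'_a-x_a)T^a$ lies in the kernel of $\kappa$, so it is killed by $p^\delta$. Hence $p^{1/2}x'_a=0$ for all $a>0$ outside $\mathcal A$. Evaluating at $b$ and at $0$, we find
\[
p^{1/2+\delta}y=\sum_{a\in\mathcal A}p^{1/2}\,T^a(b)\,x'_a\in p^{1/2+\epsilon}N .
\]
As $pN=0$, we may take $c=1+\delta-\epsilon$.
\end{proof}

\begin{thebibliography}{DHKZ24}

\bibitem[BM21]{BM}
B.~Bhatt and A.~Mathew, \emph{The arc-topology}, Duke Math. J. \textbf{170} (2021).

\bibitem[CE12]{CE}
F.~Calegari and M.~Emerton, \emph{Completed cohomology---a survey}, Non-abelian fundamental groups and Iwasawa theory, Cambridge Univ. Press, 2012.

\bibitem[CE13]{CEstable}
F.~Calegari and M.~Emerton, \emph{Hecke operators on stable cohomology}, arXiv:1311.5183.

\bibitem[CS17]{CS}
A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

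\bibitem[CT21]{CT}
A.~Caraiani and M.~Tamiozzo, \emph{On the \'etale cohomology of Hilbert modular varieties with torsion coefficients}, arXiv:2107.10081.

\bibitem[DHKZ24]{DHKZ}
P.~Daniels, P.~van Hoften, D.~Kim, and M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[Eme06]{Emerton}
M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. \textbf{164} (2006).

\bibitem[FR23]{FR}
J.~F{\ae}rgeman and S.~Raskin, \emph{The Arinkin--Gaitsgory temperedness conjecture}, Bull. Lond. Math. Soc. \textbf{55} (2023).

\bibitem[Fre90]{Freitag}
E.~Freitag, \emph{Hilbert modular forms}, Springer, 1990.

\bibitem[FS21]{FS}
L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Han20]{Hansen}
D.~Hansen, \emph{Vanishing and comparison theorems in rigid analytic geometry}, Compos. Math. \textbf{156} (2020).

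\bibitem[HK11]{HK}
A.~Huber and G.~Kings, \emph{A $p$-adic analogue of the Borel regulator and the Bloch--Kato exponential map}, J. Inst. Math. Jussieu \textbf{10} (2011).

\bibitem[HS26]{vHS}
P.~van Hoften and J.~Sempliner, \emph{A geometric Jacquet--Langlands correspondence for Shimura varieties}, arXiv:2609.08549.

\bibitem[Jia26]{Jiang}
Y.~Jiang, \emph{Classicality for Hilbert modular forms}, arXiv:2605.18426.

\bibitem[Laz65]{Lazard}
M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965).

\bibitem[LP26]{LanPan}
K.-W.~Lan and L.~Pan, \emph{Some vanishing results for the rational completed cohomology of Shimura varieties}, arXiv:2603.27932.

\bibitem[LS18]{LanStroh}
K.-W.~Lan and B.~Stroh, \emph{Nearby cycles of automorphic \'etale sheaves}, Compos. Math. \textbf{154} (2018).

\bibitem[MS63]{MS}
Y.~Matsushima and G.~Shimura, \emph{On the cohomology groups attached to certain vector valued differential forms on the product of the upper half planes}, Ann. of Math. \textbf{78} (1963).

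\bibitem[Pan22]{Pan22}
L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

\bibitem[Pan26]{Pan}
L.~Pan, \emph{Completed cohomology of Hilbert modular varieties below middle degree}, arXiv:2609.27310.

\bibitem[RR22]{RJRC}
J.~Rodrigues Jacinto and J.~E.~Rodr\'iguez Camargo, \emph{Solid locally analytic representations of $p$-adic Lie groups}, Represent. Theory \textbf{26} (2022).

\bibitem[Sch13]{Sch13}
P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013).

\bibitem[Sch15]{Sch15}
P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015).

\bibitem[Sch17]{Sch17}
P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[Ser70]{Serre}
J.-P.~Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. \textbf{92} (1970).

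\bibitem[Tam15]{Tamme}
G.~Tamme, \emph{On an analytic version of Lazard's isomorphism}, Algebra Number Theory \textbf{9} (2015).

\bibitem[TX16]{TX}
Y.~Tian and L.~Xiao, \emph{On Goren--Oort stratification for quaternionic Shimura varieties}, Compos. Math. \textbf{152} (2016).

\bibitem[Zha23]{Zhang}
M.~Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, arXiv:2309.05152.

\end{thebibliography}

\end{document}
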